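\documentclass[10pt]{article}
\usepackage[in]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\ai}{Ai}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbb P}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\Fgue}{F_{\mathrm{GUE}}}
\newcommand{\Fgoe}{F_{\mathrm{GOE}}}

\title{The KP initial value problem for the KPZ fixed point}
\author{Claude}
\date{Autonomous unpublished manuscript}

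\begin{document}
\maketitle

\begin{abstract}
The one-point distribution of the KPZ fixed point solves the KP-II equation for every initial profile. The initial data for the equation are $0$ above the profile and $-\infty$ below it, and it has been an open problem whether the equation determines the distribution. We show that by itself it does not: for the flat profile there is a continuum of solutions that are distribution functions and have the same limit at time zero. We then show that the missing condition is log-concavity in the height variable. For every upper semicontinuous profile of at most linear growth, the KPZ fixed point gives the unique log-concave solution of the initial value problem with a rapidly decaying upper tail. No growth condition is imposed in the lower tail. The proof rests on a mean value formula, which expresses any log-concave solution in terms of its values at an earlier time as an expectation over the Airy line ensemble. We also obtain a comparison principle for the KP-II equation.
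\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The KPZ fixed point
\[
	\cH(x,t),\qquad (x,t)\in\R\times\R_+,
\]
is the Markov process, constructed by Matetski, Quastel and Remenik \cite{MQR}, that is expected to describe the large-time height fluctuations of all models in the KPZ universality class. For a deterministic initial profile $\cH(\cdot,0)=h$, write
\begin{equation}\label{eq:Fh}
	F_h(t,x,r)=\prob(\cH(x,t)\le r).
\end{equation}
These functions and their multi-point versions are connected to integrable differential equations. In this paper we ask whether the equations determine the distributions.

The known equations include the following.
\begin{itemize}
\item For the narrow wedge and flat profiles, $F_h$ is a scaled GUE or GOE Tracy-Widom distribution. Both are expressed through the Painlev\'e II equation \cite{TW94,TW96}.

\item For the narrow wedge, the equal-time, multi-position distributions are governed by a matrix ODE system \cite{TW03} and, for two positions, by a scalar PDE \cite{AvM}.

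\item For every initial profile, Quastel and Remenik \cite{QR} proved that $\phi=\partial_r^2\log F_h$ solves the second Kadomtsev-Petviashvili (KP-II) equation
\begin{equation}\label{eq:KPphi}
	\partial_t\phi+\phi\,\partial_r\phi+\tfrac1{12}\partial_r^3\phi+\tfrac14\partial_r^{-1}\partial_x^2\phi=0 .
\end{equation}
They also found a matrix version for the equal-time, multi-position distributions.

\item For the narrow wedge, Baik, Prokhorov and Silva \cite{BPS} showed that the multi-time distributions of the KPZ and periodic KPZ fixed points are contour integrals of determinants governed by matrix KP-II, NLS and mKdV equations. See \cite{Rod} for discrete equations and a recent survey.
\end{itemize}

In these works the distribution is first given by a Fredholm determinant, and it is the determinant that identifies the relevant solution. For \eqref{eq:KPphi} there is a natural candidate for an intrinsic description. Since $F_h(0,x,r)$ is the indicator function of $r\ge h(x)$, the formal initial condition is
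\begin{equation}\label{eq:escarp}
	\phi(0,x,r)=\begin{cases}0,& r>h(x),\\ -\infty,& r<h(x).\end{cases}
\end{equation}
Such data lie far outside the well-posedness theory of KP-II. The right notion of solution, and its uniqueness, were left open in \cite{QR}.

The goal of this paper is to solve this problem. We prove the following.
\begin{enumerate}
\item The equation, together with the limit of the distribution function at time zero, does not determine $F_h$, even when $h=0$.
\item For every $h$, the function $F_h$ is log-concave in $r$. It is the \underline{unique} log-concave solution of \eqref{eq:KPphi}--\eqref{eq:escarp} that is regular at $r=+\infty$.
\item If $h$ is locally $\frac12$-H\"older, then uniqueness among log-concave solutions holds even if \eqref{eq:escarp} is replaced by convergence of the distribution functions.
\item Every log-concave solution satisfies a mean value formula, and log-concave approximate solutions satisfy a comparison principle with an explicit weight.
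\end{enumerate}
Thus log-concavity plays the role that the entropy condition plays for the inviscid Burgers equation.

\medskip

The proof is by duality. We regard $V=-2\phi$ at time $s$ as a killing rate for the curves of an Airy line ensemble of scale $t-s$, and show that the survival probability does not depend on $s$. As $s\uparrow t$ this probability tends to the value of the solution at time $t$. As $s\downarrow0$ the killing becomes a hard wall, and the probability tends to $F_h$. Log-concavity says exactly that $V\ge0$. It gives estimates that do not depend on the size of $V$, and this is why infinite initial data can be treated.

We state the results in the next section. Subsection~\ref{sec:org} describes the remaining sections.

\section{Statement of Main Results}\label{sec:results}

We first define the class of solutions. We then state the existence and uniqueness theorems, and after them the mean value formula on which uniqueness is based. Throughout, $a_\pm=\max(\pm a,0)$.

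\subsection{Log-concave solutions of the KP equation}

We use the KP-II equation in its integrated (Hirota) form for $f=\log F$,
\begin{equation}\label{eq:KP}
	\partial_t\partial_rf+\tfrac1{12}\partial_r^4f+\tfrac12(\partial_r^2f)^2+\tfrac14\partial_x^2f=0 .
\end{equation}
We always write $\phi=\partial_r^2\log F$. The $r$-derivative of \eqref{eq:KP} is \eqref{eq:KPphi}, with $\partial_r^{-1}\phi=\partial_rf$.

\begin{definition}[Log-concave solution]\label{def:sol}
Let $0<T<\infty$. A smooth function $F:(0,T)\times\R^2\to(0,1]$ is \emph{regular at $+\infty$} if there is $A\ge1$ such that, in the region $r\ge A(1+|x|)$,
\begin{enumerate}[(i)]
\item for every $N$ we have $1-F(t,x,r)\le C_Nr^{-N}$, uniformly in $t\in(0,T)$;
\item each partial derivative of $F$ is bounded by a polynomial in $r$, locally uniformly in $t\in(0,T)$.
\end{enumerate}
It is a \emph{log-concave solution} if, in addition, it satisfies \eqref{eq:KP} and $\phi\le0$.
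\end{definition}

No growth condition is imposed on $\log F$ or its derivatives in the region $r<A(1+|x|)$. No bound on any derivative is required to be uniform as $t\downarrow0$.

We also use a stronger form of concavity. Let $\Phi$ be the standard normal distribution function. We call $F$ \emph{Gaussian concave} if $0<F<1$ and $\Phi^{-1}(F(t,x,r))$ is concave in $r$. Since $\log\Phi$ is concave and increasing, this implies $\phi\le0$.

\subsection{The initial value problem}

Let $\UC$ be the set of upper semicontinuous functions $h:\R\to[-\infty,\infty)$, $h\not\equiv-\infty$, such that $h(x)\le A(1+|x|)$ for some $A$. This is the state space used in \cite{MQR,QR}. We give the following meaning to \eqref{eq:escarp}.

\begin{definition}[Initial condition]\label{def:ic}
A log-concave solution $F$ has \emph{initial profile} $h\in\UC$ if the following hold as $t\downarrow0$.
\begin{enumerate}
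\item[(U)] $F(t,x,r)\to1$ uniformly on compact subsets of $\{(x,r): r>h(x)\}$.
\item[(L)] $\int_\R\phi(t,x,\gamma(x))\dd x\to-\infty$ for every continuous $\gamma:\R\to\R$ such that $\gamma(x_0)<h(x_0)$ for some $x_0$.
\end{enumerate}
\end{definition}

If $h$ is continuous, then by Fatou's lemma (L) holds whenever $\phi\to-\infty$ pointwise below the graph of $h$. The integral makes the condition meaningful for narrow wedges as well. We also consider two alternatives to (L) that involve no derivatives.
\begin{enumerate}
\item[(L$'$)] $\int_I\log F(t,x,r)\dd x\to-\infty$ for every bounded open interval $I$ and every $r<\sup_Ih$.
\item[(L$''$)] $F(t,x,r)\to0$ whenever $r<h(x)$.
\end{enumerate}
For continuous $h$, (L$''$) implies (L$'$), again by Fatou's lemma.

\begin{thm}[Existence]\label{thm:exist}
For every $h\in\UC$ and every $T$, the function $F_h$ in \eqref{eq:Fh} is a log-concave solution with initial profile $h$. It is Gaussian concave, and it also satisfies \textup{(L$'$)} and \textup{(L$''$)}.
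\end{thm}

The fact that $F_h$ satisfies the equation is the theorem of Quastel and Remenik. Our main result is the converse.

\begin{thm}[Uniqueness]\label{thm:unique}
For every $h\in\UC$, the function $F_h$ is the only log-concave solution with initial profile $h$.

More precisely, let $F$ be a log-concave solution that satisfies \textup{(U)}. Then $F\ge F_h$, and $F=F_h$ in each of the following cases.
\begin{enumerate}[(a)]
\item $F$ satisfies \textup{(L)}.
\item $F$ is Gaussian concave and satisfies \textup{(L$'$)}.
\item $h$ is real valued and locally $\frac12$-H\"older continuous, and $F$ satisfies \textup{(L$''$)}.
\end{enumerate}
\end{thm}

In particular, $F_h$ is the smallest log-concave solution that tends to $1$ above the graph of $h$. The next result shows that in case (c) one can omit neither log-concavity nor the assumption on $h$.

\begin{prop}[Non-uniqueness]\label{prop:nonunique}\hfill
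\begin{enumerate}[(i)]
\item For $h=0$ there is a continuum of solutions of \eqref{eq:KP} that are regular at $+\infty$, are distribution functions in $r$, and satisfy \textup{(U)} and \textup{(L$''$)}.
\item For the narrow wedge, given by $h(0)=0$ and $h(x)=-\infty$ for $x\ne0$, there is a continuum of log-concave solutions that satisfy \textup{(U)} and \textup{(L$''$)}.
\end{enumerate}
\end{prop}

\subsection{A mean value formula and a comparison principle}

Let $\cA_1>\cA_2>\cdots$ be the stationary Airy line ensemble \cite{PrS,CH}. For $t>0$ and $x,r\in\R$, define the curves $X_1<X_2<\cdots$ by
\begin{equation}\label{eq:X}
	X_i(y)=X_i^{t,x,r}(y)=r+\frac{(y-x)^2}{t}-t^{1/3}\cA_i\big(t^{-2/3}(y-x)\big),\qquad y\in\R .
\end{equation}
The expected density of the points $X_i(y)$ at height $z$ is
\begin{equation}\label{eq:rho}
	\rho^{t,x,r}(y,z)=t^{-1/3}\int_\xi^\infty\ai(v)^2\dd v,\qquad \xi=t^{-1/3}\Big(r+\frac{(y-x)^2}{t}-z\Big).
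\end{equation}
For a continuous function $V:\R^2\to[0,\infty)$, set
\begin{equation}\label{eq:T}
	Y[V]=\sum_{i=1}^\infty\int_\R V(y,X_i(y))\dd y\in[0,\infty],\qquad \cT[V](t,x,r)=\E\, e^{-Y[V]} .
\end{equation}

\begin{thm}[Mean value formula]\label{thm:mean}
If $F$ is a log-concave solution, then for all $0<s<t<T$ and $x,r\in\R$,
\begin{equation}\label{eq:mean}
	F(t,x,r)=\cT[-2\phi(s,\cdot,\cdot)](t-s,x,r).
\end{equation}
\end{thm}

For a function $F$ that is not a solution, let $\cR$ denote the left-hand side of \eqref{eq:KPphi}.

\begin{thm}[Comparison principle]\label{thm:comp}
Let $F$ be regular at $+\infty$, with $\phi\le0$. Assume that each partial derivative of $\log F$ grows at most polynomially in $(x,r)$, locally uniformly in $t$. Then, for $0<s<t<T$,
\begin{equation}\label{eq:comp}
	-2D_-\le F(t,x,r)-\cT[-2\phi(s,\cdot,\cdot)](t-s,x,r)\le 2D_+,
\end{equation}
where
\[
	D_\pm=\int_s^t\!\iint_{\R^2}\rho^{t-s',x,r}(y,z)\,\cR_\pm(s',y,z)\dd y\dd z\dd s' .
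\]
\end{thm}

Thus a sign of the residual $\cR$ gives an inequality for $F$. A small residual gives an error bound that does not depend on the size of $\phi$.

\subsection{Organization of the rest of the paper}\label{sec:org}

Section~\ref{sec:disc} contains the proof of Proposition~\ref{prop:nonunique} and a comparison with earlier work. In Section~\ref{sec:det} we study $\cT[V]$ for compactly supported $V$ and derive the basic duality identity. In Section~\ref{sec:mean} we remove the assumption of compact support and prove Theorems~\ref{thm:mean} and~\ref{thm:comp}. Theorem~\ref{thm:exist} is proved in Section~\ref{sec:exist}, and Theorem~\ref{thm:unique} in Section~\ref{sec:unique}.

\section{Discussions on the results and comparison with existing works}\label{sec:disc}

\subsection{Self-similar solutions: proof of Proposition~\ref{prop:nonunique}}

For $0<\alpha\le1$, let $q=q_\alpha$ be the solution of the Painlev\'e II equation $q''=\xi q+2q^3$ with $q(\xi)\sim\alpha\ai(\xi)$ as $\xi\to+\infty$. We use the following classical facts \cite{AS,HM}. The function $q_\alpha$ is smooth on $\R$, is positive on $[0,\infty)$, and depends continuously on $\alpha$ in $C^1_{\rm loc}$. For $\alpha<1$ it tends to $0$ as $\xi\to-\infty$. The function $q_1$ is positive on $\R$, and $q_1(\xi)-\sqrt{|\xi|/2}\to0$ as $\xi\to-\infty$. Set
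\begin{equation}\label{eq:H}
	H(\xi)=\int_\xi^\infty q^2=q'(\xi)^2-\xi q(\xi)^2-q(\xi)^4 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:nonunique}]
(i) Let $\log F=\ell(4^{1/3}t^{-1/3}r)$, where $\ell(\xi)=-\frac12\int_\xi^\infty(H+q)$. Equation \eqref{eq:KP} becomes $\ell''''+6(\ell'')^2=\xi\ell''+\ell'$. This holds because both sides equal $\frac12(q+\xi q'+(q')^2-2\xi q^2-q^4)$. Regularity at $+\infty$ and (U) follow from the decay of $q$, and different $\alpha$ give different upper tails. For $\alpha=1$ we have $e^\ell=\Fgoe$. We show that $e^\ell$ is a distribution function for all $\alpha<1$ close to $1$. This also gives (L$''$).

Fix $\xi_0\le-16$ such that $H(\xi_0)>1$ and $q(\xi_0)<\sqrt{|\xi_0|/2}+1$ when $\alpha=1$. For $\alpha$ close to $1$ these inequalities persist, and $q>0$ on $[\xi_0,\infty)$. Hence $H+q>0$ on that interval. Let $L$ be a tangent line of the concave function $\sqrt{|\xi|/2}+1$ on $(-\infty,\xi_0]$. Wherever $|q|>L$ we have $|q|''=|q|(2q^2-|\xi|)>0$, so $|q|-L$ has no positive local maximum. It is negative at $\xi_0$ and near $-\infty$, and therefore $|q|\le L$. Since $L$ was arbitrary,
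\[
	q(\xi)^2\le\big(\sqrt{|\xi|/2}+1\big)^2\le|\xi|-1,\qquad \xi\le\xi_0 .
\]
By \eqref{eq:H}, $H\ge q^2$ for $\xi\le\xi_0$. Also $H>1$ there, and so $H>|q|$. Thus $\ell$ is increasing. Finally $\ell(-\infty)=-\infty$, because $H>1$ and $q\to0$.

(ii) Let $\log F=\ell(t^{-1/3}r+t^{-4/3}x^2)$, where now $\ell(\xi)=-\int_\xi^\infty H$. Equation \eqref{eq:KP} becomes $\ell''''+6(\ell'')^2=4\xi\ell''-2\ell'$, and both sides equal $2q^4-2\xi q^2-2(q')^2$. Since $\ell''=-q^2\le0$ and $\ell(-\infty)=-\infty$, every $\alpha\in(0,1]$ gives a log-concave solution that satisfies (U) and (L$''$).
\end{proof}

These self-similar solutions are well known; see \cite{QR} and \cite[Section~3.1]{BPS}. Theorem~\ref{thm:unique} shows that for $\alpha<1$ the solutions in (i) are not log-concave, and that those in (ii) violate (L).

\subsection{The case of the narrow wedge: multi-point distributions}

Let $\cH$ start from the narrow wedge, as in \cite{BPS}. Fix distinct positions $x_1,\dots,x_m$ and heights $r_1,\dots,r_m$. Define $h(x_i)=-r_i$, and $h=-\infty$ elsewhere. Since $\cH(\cdot,t)$ is a scaled copy of $\cA_1$ minus a parabola, formula \eqref{eq:var} below gives
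\[
	\prob\Big(\bigcap_{i=1}^m\{\cH(x_i-x,t)\le r_i+r\}\Big)=F_h(t,x,r).
\]
Hence the scalar KP initial value problem determines all equal-time, multi-position distributions, that is, the law of the Airy$_2$ process. By the Markov property, the two-time distribution is the expectation of
\[
	\mathbf 1_{\cH(x_1,t_1)\le r_1}\,F_{\cH(\cdot,t_1)}(t_2-t_1,x_2,r_2),
\]
so it is also obtained from solutions of this problem. We do not prove uniqueness for the matrix KP equations of \cite{QR,BPS}, and we do not treat the periodic KPZ fixed point.

\subsection{Earlier work on the KP and KdV equations}

The KP-II equation is globally well posed in $L^2$ \cite{Bou}, and for $L^2$ perturbations of a line soliton \cite{MST}. For the KdV equation, solutions have been constructed from data that decay at $+\infty$ and are very general at $-\infty$ \cite{GR}, and bounded solutions are unique \cite{CKV}. These results do not cover \eqref{eq:escarp}. In spirit, Theorem~\ref{thm:unique} is closer to Widder's theorem on the heat equation \cite{Wid}, in which a sign condition replaces a growth condition.

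Several ingredients of our proof are known. Fredholm determinant formulas for expectations such as \eqref{eq:T} are due to Borodin, Corwin and Remenik \cite{BCR}. The linear evolution of scattering data, and the resulting determinantal solutions of KP, go back to \cite{ZS,PS}. Quastel and Rodriguez \cite{QRo} recently gave an Airy path integral representation for the KP equation. They also used the equation, with curvature and tail bounds, to find the leading lower tail of $F_h$ for asymptotically quadratic profiles. We make no claim to the idea of representing KP solutions by such expectations. The point of Theorem~\ref{thm:mean} is that every solution in an intrinsically defined class has this form. The estimate in Subsection~\ref{sec:apriori} is a variant of Kato's local smoothing argument \cite{Kato,Saut}. Log-concavity of the Tracy-Widom distributions and of the Airy$_2$ process was studied by Baslingker and Krishnapur \cite{BK}.

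\section{The Airy line ensemble in a compactly supported potential}\label{sec:det}

\subsection{A review of the Airy line ensemble}

Define
\begin{equation}\label{eq:S}
	S(t,y,z)=\frac1{2\pi\ii}\int_{\re w=\kappa}e^{tw^3/3+yw^2+zw}\dd w
	=t^{-1/3}e^{\frac{2y^3}{3t^2}-\frac{zy}t}\ai\big(t^{-4/3}y^2-t^{-1/3}z\big),
\end{equation}
where $t\kappa+y>0$. For $\lambda\ge0$, set
\[
	\psi_\lambda(y,z)=S(t,y-x,z-r-\lambda),\qquad \psi^*_\lambda(y,z)=S(t,x-y,z-r-\lambda).
\]
Then
\begin{equation}\label{eq:linear}
	\partial_y\psi=\partial_z^2\psi,\qquad \partial_y\psi^*=-\partial_z^2\psi^*,\qquad
	\partial_t\psi=\tfrac13\partial_z^3\psi,\qquad \partial_t\psi^*=\tfrac13\partial_z^3\psi^* .
\end{equation}
Let $p(y,z)=(4\pi y)^{-1/2}e^{-z^2/(4y)}$ for $y>0$, and $p(y,z)=0$ for $y\le0$. All Brownian motions in this paper have transition density $p$. We use the following known facts.
\begin{enumerate}[label={\bfseries (A\arabic*)},leftmargin=*]
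\item The points $(y,X_i(y))$, with $y$ in a finite set, form a determinantal process with kernel
\[
	K(y,z;y',z')=\int_0^\infty\psi_\lambda(y,z)\psi_\lambda^*(y',z')\dd\lambda-p(y-y',z-z').
\]
This is the extended Airy kernel \cite{PrS,Joh} in the variables \eqref{eq:X}, after a transposition and a conjugation.

\item For $h\in\UC$, the variational formula of \cite{MQR} states that
\begin{equation}\label{eq:var}
	F_h(t,x,r)=\prob\big(X_1^{t,x,r}(y)\ge h(y)\text{ for all }y\in\R\big).
\end{equation}

\item The variable $4^{1/3}\sup_v(\cA_1(v)-v^2)$ has distribution function $\Fgoe$ \cite{Joh}. By stationarity and a union bound over unit intervals, $\Xi=\sup_v(\cA_1(v)-v^2/2)$ satisfies $\prob(\Xi>a)\le Ce^{-a}$. Note that
\begin{equation}\label{eq:Xlower}
	X_1(y)\ge r+\frac{(y-x)^2}{2t}-t^{1/3}\Xi .
\end{equation}

\item In the sense of finite-dimensional distributions, $\cA_1$ is a limit of affine rescalings of the largest eigenvalue of a Hermitian Brownian bridge. By the Brownian Gibbs property, the law of $X_1$ on a compact interval is absolutely continuous with respect to that of a Brownian motion with a Gaussian starting point. See \cite{CH}.
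\end{enumerate}

\subsection{A Fredholm determinant}

In the rest of this section, $V\ge0$ belongs to $C_c^\infty(\R^2)$. Let $P$ be convolution with $p$ on $\R^2$, let $P^*$ be its transpose, and write $\langle a,b\rangle=\iint ab\dd y\dd z$. Define
\begin{equation}\label{eq:Dyson}
	\Psi_\mu=\sum_{k\ge0}(-PV)^k\psi_\mu,\qquad \Psi^*_\lambda=\sum_{k\ge0}(-P^*V)^k\psi^*_\lambda .
\end{equation}
These Volterra series converge to smooth solutions of
\begin{equation}\label{eq:heat}
	\partial_y\Psi=\partial_z^2\Psi-V\Psi,\qquad -\partial_y\Psi^*=\partial_z^2\Psi^*-V\Psi^* .
\end{equation}
On compact sets, $\Psi_\mu$ and its derivatives are $O(e^{-\mu})$, and similarly for $\Psi_\lambda^*$. Set
\begin{equation}\label{eq:M}
	M(\lambda,\mu)=\langle\psi^*_\lambda,V\Psi_\mu\rangle=\langle V\Psi^*_\lambda,\psi_\mu\rangle,\qquad \lambda,\mu\ge0 .
\end{equation}
The next lemma is a form of the path integral formula of \cite{BCR}. We include the short proof.

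\begin{lem}\label{lem:det}
We have $\cT[V](t,x,r)=\det(1-M)_{L^2(\R_+)}$, where the determinant is defined by its Fredholm series.
\end{lem}

\begin{proof}
Let $\delta>0$, and let $Q(y,z)=1-e^{-\delta V(y,z)}$ for $y\in\delta\mathbb Z$. By (A1),
\[
	\E\exp\Big(-\delta\sum_{y\in\delta\mathbb Z}\sum_iV(y,X_i(y))\Big)=\det(1-QK).
\]
The operator acts on finitely many copies of a bounded interval. It is trace class since its kernel is smooth on each pair of copies. Let $P_\delta$ be the operator with kernel $p(y-y',z-z')$ on this space. It is strictly triangular, so $\det(1+QP_\delta)=1$. Factoring out $1+QP_\delta$ and using cyclicity, we find $\det(1-QK)=\det(1-M_\delta)_{L^2(\R_+)}$, where
\[
	M_\delta(\lambda,\mu)=\sum_{k\ge0}\ \sum_{y\in\delta\mathbb Z}\int\psi^*_\lambda\,Q(-P_\delta Q)^k\psi_\mu\dd z .
\]
The $k$-th term is bounded by $C^{k+1}e^{-\lambda-\mu}/k!$. As $\delta\to0$ it converges, as a Riemann sum, to $\langle\psi_\lambda^*,V(-PV)^k\psi_\mu\rangle$. Hadamard's inequality and dominated convergence give $\det(1-M_\delta)\to\det(1-M)$.

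On the left-hand side, the Riemann sum for each $i$ converges almost surely. The expectation of the sum over $i$ converges to $\langle\rho^{t,x,r},V\rangle=\E Y[V]$. By Scheff\'e's lemma the exponent converges to $-Y[V]$ in $L^1$.
\end{proof}

The products of the functions \eqref{eq:Dyson} obey two conservation laws. Omitting the indices on $\Psi_\mu$ and $\Psi^*_\lambda$, and using subscripts for derivatives, set
\[
	\varrho_{\lambda\mu}=\Psi\Psi^*,\qquad j_{\lambda\mu}=\Psi_z\Psi^*-\Psi\Psi^*_z,\qquad
	\Pi_{\lambda\mu}=\Psi_{zz}\Psi^*-2\Psi_z\Psi^*_z+\Psi\Psi^*_{zz}.
\]
A direct calculation from \eqref{eq:heat} gives
\begin{equation}\label{eq:cons}
	\partial_y\varrho=\partial_zj,\qquad \partial_yj=\partial_z\Pi-2V_z\varrho .
\end{equation}

\begin{lem}\label{lem:dM}
The derivative of $M(\lambda,\mu)$ with respect to $V$ in the direction $U\in C_c^\infty$ is $\langle\varrho_{\lambda\mu},U\rangle$. Moreover,
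\begin{equation}\label{eq:dtM}
	\partial_tM(\lambda,\mu)=-\big\langle\varrho_{\lambda\mu},\tfrac1{12}V_{zzz}-\tfrac12VV_z\big\rangle-\tfrac14\langle j_{\lambda\mu},V_y\rangle .
\end{equation}
\end{lem}

\begin{proof}
The first claim follows by differentiating $M=\sum_k\langle\psi^*,V(-PV)^k\psi\rangle$ term by term. For the second, put $a=V\Psi$ and $a^*=V\Psi^*$. By \eqref{eq:linear} and \eqref{eq:M},
\[
	3\partial_tM=\langle\psi^*_{zzz},a\rangle+\langle a^*,\psi_{zzz}\rangle .
\]
Now $\psi=\Psi+Pa$ and $\psi^*=\Psi^*+P^*a^*$. Since $\partial_z^3$ is antisymmetric and commutes with $P$, we have $\langle\partial_z^3P^*a^*,a\rangle+\langle a^*,\partial_z^3Pa\rangle=0$. Hence
\[
	3\partial_tM=\langle V,\Psi\Psi^*_{zzz}+\Psi_{zzz}\Psi^*\rangle=\big\langle V,\tfrac14\partial_z^3\varrho+\tfrac34\partial_z\Pi\big\rangle .
\]
Insert $\partial_z\Pi=\partial_yj+2V_z\varrho$ and integrate by parts.
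\end{proof}

\subsection{Bounds that do not depend on the size of the potential}

For $A\ge1$, let $\Omega_A=\{(y,z):z\le A(1+|y|)\}$.

\begin{lem}\label{lem:bounds}
Let $V$ be supported in $\Omega_A$, let $t$ lie in a compact set $J\subset(0,\infty)$, and let $x=0$ and $r\in\ii[-1,1]$. Then, on $\Omega_A$,
\begin{equation}\label{eq:Psibound}
	|\Psi_\mu(y,z)|\le Ce^{-\mu+z+y-cy_-^3},\qquad |\Psi^*_\lambda(y,z)|\le Ce^{-\lambda+z-y-cy_+^3}.
\end{equation}
For every partial derivative $\partial^\beta$ in $(t,x,r)$, including that of order zero,
\begin{equation}\label{eq:Mbound}
	|\partial^\beta M(\lambda,\mu)|\le C_\beta e^{-\lambda-\mu}.
\end{equation}
The constants $C,C_\beta,c>0$ depend on $A$ and $J$, but not on $V$.
\end{lem}

\begin{proof}
In \eqref{eq:S}, take $\kappa=1+y_-/t$ and $w=\kappa+\ii k$. For real $z$, the modulus of the integrand is
\[
	e^{t/3+y+z-(t+y)k^2}\quad(y\ge0),\qquad
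	e^{t/3-y^2/t-2|y|^3/(3t^2)+z(1+|y|/t)-tk^2}\quad(y<0).
\]
An imaginary value of $r$ contributes a factor of at most $e^{|k|}$, and derivatives contribute powers of $w$. It follows that
\begin{equation}\label{eq:psibound}
	|\partial^\beta\psi_\mu(y,z)|\le Ce^{-\mu+z+y-cy_-^3}\qquad\text{if $y\ge0$ or $(y,z)\in\Omega_A$.}
\end{equation}

Let $u_\mu=\Psi_\mu-\psi_\mu$. It solves $u_y=u_{zz}-Vu-V\psi$ and vanishes for large negative $y$. Let $B$ be a Brownian motion started at $z$ and killed at rate $V(y-\sigma,B(\sigma))$ at time $\sigma$. If $\zeta$ is the killing time, the Feynman-Kac formula gives
\[
	\partial^\beta u_\mu(y,z)=-\E\big[\partial^\beta\psi_\mu(y-\zeta,B(\zeta));\ \zeta<\infty\big].
\]
The point $(y-\zeta,B(\zeta))$ lies in $\Omega_A$, and $(y-\zeta)_-\ge y_-$. Since $e^{B(\sigma)-\sigma}$ is a positive martingale, optional stopping shows that $\partial^\beta u_\mu$ satisfies the bound in \eqref{eq:psibound} on all of $\R^2$. This proves the first inequality in \eqref{eq:Psibound}. The second follows in the same way from $u^*_\lambda=\Psi^*_\lambda-\psi^*_\lambda$.

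On $\Omega_A\cap\{y\le0\}$, the right-hand side of \eqref{eq:psibound} is also at most $Ce^{-\mu-2z+4y}$. Using the martingale $e^{-2B(\sigma)-4\sigma}$ as well, we obtain
\begin{equation}\label{eq:ubound}
	|\partial^\beta u_\mu(0,z)|\le Ce^{-\mu}\min(e^z,e^{-2z}),
\end{equation}
and the same for $u^*$.

Following the splitting used in \cite{MQR}, consider $\int(u\psi^*+\psi u^*+uu^*)(y,z)\dd z$. The integrand equals $\Psi\Psi^*-\psi\psi^*$, and $u,u^*$ have Gaussian decay in $z$. By the first identity in \eqref{eq:cons}, used for $V$ and for the zero potential, the integral does not depend on $y$. For large $y$ we have $u^*=0$, and the integral equals $-\langle\psi^*,V\Psi\rangle$. Thus
\[
	M(\lambda,\mu)=-\int_\R(u_\mu\psi_\lambda^*+\psi_\mu u_\lambda^*+u_\mu u_\lambda^*)(0,z)\dd z .
\]
Now \eqref{eq:Mbound} follows from \eqref{eq:psibound} at $y=0$ and \eqref{eq:ubound}.
\end{proof}

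\subsection{The duality identity}

In this subsection $x=r=0$. We write $\cT[V](t)$ and $\rho^t$ for $\cT[V](t,0,0)$ and $\rho^{t,0,0}$. For functions $V,W$ of $(s,y,z)$, set
\begin{equation}\label{eq:E}
	\cE[V,W]=V_s+\tfrac1{12}V_{zzz}-\tfrac12VV_z+\tfrac14W_y .
\end{equation}
The system $\cE[V,W]=0$, $V_y=W_z$ is the KP-II equation for $V=-2\phi$.

\begin{prop}\label{prop:dual}
For every $t>0$ and every nonnegative $V\in C_c^\infty(\R^2)$ there are smooth functions $\rho_V^t$ and $j_V^t$ on $\R^2$ with the following properties.
\begin{enumerate}[(a)]
\item $0\le\rho^t_V\le\rho^t$.
\item Suppose that $V$ is supported in $\Omega_A$ and that $t$ lies in a compact set $J\subset(0,\infty)$. If $Q$ is a unit square with center $(y,z)$ that meets $\Omega_A$, then
\[
	\|\rho_V^t\|_{L^\infty(Q)}+\|\partial_z\rho_V^t\|_{L^2(Q)}+\|j_V^t\|_{L^2(Q)}\le C_{A,J}\,e^{-|y|-|z|}.
\]
\item Let $V(s,y,z)\ge0$ and $W(s,y,z)$ be smooth, and supported in a fixed compact set of $(y,z)$. Then, for $s<t$,
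\begin{equation}\label{eq:dual}
	\frac{\mathrm d}{\mathrm ds}\cT[V(s)](t-s)=-\big\langle\rho^{t-s}_{V(s)},\cE[V,W]\big\rangle-\tfrac14\big\langle j^{t-s}_{V(s)},V_y-W_z\big\rangle .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For a continuous kernel $N$ with $|N(\lambda,\mu)|\le Ce^{-\lambda-\mu}$, differentiating the Fredholm series gives
\[
	\Lambda(N):=-\frac{\mathrm d}{\mathrm d\epsilon}\det(1-M-\epsilon N)\Big|_{\epsilon=0}
	=\det(1-M)\int N(\lambda,\lambda)\dd\lambda+\iint D(\mu,\lambda)N(\lambda,\mu)\dd\lambda\dd\mu,
\]
where $D$ is the first Fredholm minor of $M$. By \eqref{eq:Mbound} and Hadamard's inequality, $|D|\le C_{A,J}$. Also $|\det(1-M)|\le1$ by Lemma~\ref{lem:det}. Define $\rho_V^t(y,z)$ and $j_V^t(y,z)$ by applying $\Lambda$ to the kernels $\varrho_{\lambda\mu}(y,z)$ and $j_{\lambda\mu}(y,z)$.

(a) Let $U\ge0$ be a test function. Differentiating $\cT[V+\epsilon U]$ at $\epsilon=0+$, and using Lemmas~\ref{lem:det} and~\ref{lem:dM}, we find
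\[
	\langle\rho_V^t,U\rangle=\E\big[e^{-Y[V]}Y[U]\big].
\]
Since $V\ge0$, this lies between $0$ and $\E Y[U]=\langle\rho^t,U\rangle$.

(b) Let $Q'\subset\Omega_{5A}$ be the square of side $3$ concentric with $Q$. Take $\eta\in C_c^\infty(Q')$ with $\eta=1$ on $Q$. Multiply the first equation in \eqref{eq:heat} by $\eta^2\Psi$ and integrate. The term $\iint V\eta^2\Psi^2$ has a favorable sign and can be dropped. This gives $\|\Psi_z\|_{L^2(Q)}\le C\sup_{Q'}|\Psi|$, and the same holds for $\Psi^*$. Hence the three norms in (b), taken for $\varrho_{\lambda\mu}$ and $j_{\lambda\mu}$, are at most
\[
	C\sup_{Q'}|\Psi_\mu|\,\sup_{Q'}|\Psi^*_\lambda|\le Ce^{-\lambda-\mu+2z-c(|y|-2)_+^3}\le Ce^{-\lambda-\mu-|y|-|z|}.
\]
Here we used \eqref{eq:Psibound} with $5A$ in place of $A$, and $z\le5A(1+|y|)$. Now apply $\Lambda$ and Minkowski's inequality.

(c) Lemmas~\ref{lem:det} and~\ref{lem:dM} give \eqref{eq:dual} for $W=0$. By \eqref{eq:cons}, $\partial_y\rho_V=\partial_zj_V$. Hence $\langle\rho_V,W_y\rangle=\langle j_V,W_z\rangle$, and the right-hand side of \eqref{eq:dual} does not depend on $W$.
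\end{proof}

\section{The mean value formula: proof of Theorems~\ref{thm:mean} and~\ref{thm:comp}}\label{sec:mean}

In this section $F$ is regular at $+\infty$ and $\phi\le0$. The hypotheses of both theorems are invariant under translations in $(x,r)$, so it is enough to prove them at $x=r=0$. We call the variables of $F$ $(s,y,z)$, and set
\begin{equation}\label{eq:gVW}
	g=-\log F,\qquad V=2g_{zz}\ge0,\qquad W=2g_{yz}.
\end{equation}
Then $V_y=W_z$ and $\cE[V,W]=-2\cR$.

On a ball of fixed size, $\|\partial^\beta u\|_\infty\le C\|u\|_\infty^{1/2}\|u\|_{C^{2|\beta|}}^{1/2}$. Apply this to $u=1-F$, and use (i) and (ii) of Definition~\ref{def:sol}. After increasing $A$, we obtain, for all $\beta$ and $N$,
\begin{equation}\label{eq:decay}
	|\partial^\beta g(s,y,z)|\le C_{\beta,N}\,z^{-N}\qquad\text{for }z\ge A(1+|y|),
\end{equation}
locally uniformly in $s\in(0,T)$. In particular, $W=-\int_z^\infty V_y$.

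\subsection{An a priori estimate}\label{sec:apriori}

We first show that the equation itself limits the growth of a solution in the lower tail.

\begin{lem}\label{lem:apriori}
Let $F$ be a log-concave solution and let $[s_1,s_2]\subset(0,T)$. There is $C$ such that, for all $L\ge1$,
\begin{equation}\label{eq:poly}
	\int_{s_1}^{s_2}\!\iint_{[-L,L]^2}\big(V^2+V_z^2+W^2\big)\dd y\dd z\dd s\le CL^C .
\end{equation}
\end{lem}

\begin{proof}
Let $s\in[s_1/3,s_2]$, let $R$ be large, and set
\[
	\theta=z+R-\frac{y^2}{T+1-s}.
\]
Then $\theta_s+\frac14\theta_y^2=0$ and $\theta_{yy}<0$. The set $\{\theta>0,\ z\le R\}$ is bounded, has area $O(R^{3/2})$, and $\theta\le2R$ on it. The rest of $\{\theta>0\}$ lies in the region \eqref{eq:decay}. Thus all integrations by parts below are justified, and the part $z>R$ contributes $O(1)$ to each integral. Unmarked integrals are over $(y,z)\in\R^2$.

Let $w=\theta_+^5$. Since $V_y=W_z$,
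\[
	\int Ww_y=\int W\,\partial_z(w\theta_y)=-\int V_yw\theta_y=\int V(w_z\theta_y^2+w\theta_{yy}).
\]
Multiplying $\cE[V,W]=0$ by $w$, and using $w_s+\frac14w_z\theta_y^2=0$, we find
\[
	\frac{\mathrm d}{\mathrm ds}\int Vw+\frac14\int V^2w_z=\frac1{12}\int Vw_{zzz}+\frac14\int Vw\,\theta_{yy}\le\frac1{12}\int Vw_{zzz}.
\]
Put $m(s)=\int V\theta_+^5$ and $E(s)=\int V^2\theta_+^4$. The last inequality reads $m'+\frac54E\le5\int V\theta_+^2$. By the Cauchy-Schwarz inequality,
\[
	\int V\theta_+^2\le CR^{3/4}E^{1/2}+C,\qquad m\le CR^{15/4}E^{1/2}+C.
\]
Hence
\[
	m'\le CR^{3/2}-E\le C'R^{3/2}-cR^{-15/2}m^2 .
\]
This Riccati inequality implies $m(s_1/2)\le CR^{15/2}$, whatever the value of $m(s_1/3)$. Integrating the first inequality, and using $m\ge0$, we get
\begin{equation}\label{eq:level0}
	\int_{s_1/2}^{s_2}E(s)\dd s\le CR^{15/2}.
\end{equation}

Next let $w=\theta_+^7$, and multiply $\cE[V,W]=0$ by $2Vw$. We use
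\[
	\int VV_{zzz}w=\frac32\int V_z^2w_z-\frac12\int V^2w_{zzz},\qquad
	\int VW_yw=\frac12\int W^2w_z-\int VW\theta_yw_z,
\]
together with $w_s=-\frac14\theta_y^2w_z$. The result is
\begin{equation}\label{eq:level1}
	\frac{\mathrm d}{\mathrm ds}\int V^2w+\int\Big[\frac14V_z^2+\frac13V^3+\frac14(W-\theta_yV)^2\Big]w_z=\frac1{12}\int V^2w_{zzz}=\frac{35}2E .
\end{equation}
We have $\int V^2w\le CR^3E+C$. By \eqref{eq:level0}, there is a time in $[s_1/2,s_1]$ at which $\int V^2w\le CR^{11}$. Integrate \eqref{eq:level1} from that time to $s_2$. Since $V\ge0$, we obtain
\[
	\int_{s_1}^{s_2}\!\int_{\{\theta\ge1\}}\big[V^2+V_z^2+(W-\theta_yV)^2\big]\le CR^{11}.
\]
Take $R=C_0L^2$ with $C_0$ large. Then $\theta\ge1$ and $|\theta_y|\le2L$ on $[-L,L]^2$, and \eqref{eq:poly} follows.
\end{proof}

\subsection{Removing the cutoffs}

\begin{lem}\label{lem:cutoff}
Let $0<s_1<s_2<t$, and assume that \eqref{eq:poly} holds. Then
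\begin{equation}\label{eq:cutoff}
	\pm\Big(\cT[V(s_2)](t-s_2)-\cT[V(s_1)](t-s_1)\Big)\le2\int_{s_1}^{s_2}\langle\rho^{t-s},\cR_\pm(s)\rangle\dd s .
\end{equation}
\end{lem}

\begin{proof}
We use two cutoffs. The first acts where \eqref{eq:decay} holds, and its error is estimated by Proposition~\ref{prop:dual}(a). The error of the second is estimated by \eqref{eq:poly} and Proposition~\ref{prop:dual}(b). Note that if $0\le V_n\le V$ and $V_n\to V$ pointwise, then $Y[V_n]\to Y[V]$ by Fatou's lemma, and so $\cT[V_n]\to\cT[V]$.

Let $\chi_0:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R>A$, set
\[
	\widetilde V=\chi_0\big(z-R-A\sqrt{1+y^2}\big)V,\qquad \widetilde W=-\int_z^\infty\widetilde V_y .
\]
Then $\widetilde V_y=\widetilde W_z$, and both functions are supported in $\Omega=\{z\le R+1+A\sqrt{1+y^2}\}\subset\Omega_{R+1+A}$. The difference $V-\widetilde V$ is supported in $\{z\ge R+A|y|\}$, where all derivatives of $V$ and $\widetilde V$ are $O(z^{-N})$. Hence $W-\widetilde W$ and $W_y-\widetilde W_y$ are $O((R+|y|)^{-N})$ everywhere. It follows that $\widetilde V,\widetilde W$ satisfy \eqref{eq:poly}, and that
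\begin{equation}\label{eq:Etilde}
	\big(-\cE[\widetilde V,\widetilde W]\big)_\pm\le2\cR_\pm+C(R+|y|)^{-4}\mathbf 1_\Omega ,
\end{equation}
with $C$ independent of $R$.

Now fix $R$. Let $\chi(y,z)=\chi_1(y/L,z/L)$, where $0\le\chi_1\le1$ is smooth, equals $1$ on $[-1,1]^2$, and is supported in $[-2,2]^2$. We apply \eqref{eq:dual} to the pair $(\chi\widetilde V,\chi\widetilde W)$. We have
\begin{align*}
	\cE[\chi\widetilde V,\chi\widetilde W]-\chi\cE[\widetilde V,\widetilde W]
	&=\tfrac14\partial_z(\chi_z\widetilde V_z)+\tfrac1{12}\chi_{zzz}\widetilde V+\tfrac12(\chi-\chi^2)\widetilde V\widetilde V_z-\tfrac12\chi\chi_z\widetilde V^2+\tfrac14\chi_y\widetilde W,\\
	(\chi\widetilde V)_y-(\chi\widetilde W)_z&=\chi_y\widetilde V-\chi_z\widetilde W .
\end{align*}
The right-hand sides are supported in $\Omega\cap([-2L,2L]^2\setminus(-L,L)^2)$. In \eqref{eq:dual}, integrate the term $\partial_z(\chi_z\widetilde V_z)$ by parts. This term and the second line are then paired with $\partial_z\rho_{\chi\widetilde V}$ and $j_{\chi\widetilde V}$, and by \eqref{eq:poly} they have polynomially bounded $L^2$ norms in $(s,y,z)$. The other terms are paired with $\rho_{\chi\widetilde V}$ and have polynomially bounded $L^1$ norms. By Proposition~\ref{prop:dual}(b), their total contribution over $[s_1,s_2]$ is at most $C_RL^Ce^{-L}$.

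For the remaining term $\chi\cE[\widetilde V,\widetilde W]$, use Proposition~\ref{prop:dual}(a) and \eqref{eq:Etilde}. Letting $L\to\infty$, we obtain \eqref{eq:cutoff} for $\widetilde V$, with the additional error
\[
	C\int_{s_1}^{s_2}\!\iint_\Omega(R+|y|)^{-4}\rho^{t-s}(y,z)\dd y\dd z\dd s .
\]
By \eqref{eq:rho}, $\rho^{t-s}\le C(1+z_+)^{1/2}e^{-z_-}$ for $s\in[s_1,s_2]$. The error is therefore at most $C\int(R+|y|)^{-5/2}\dd y$. Let $R\to\infty$.
\end{proof}

\subsection{The short time limit}

\begin{lem}\label{lem:short}
For $0<t<T$, we have $\cT[V(t-\epsilon)](\epsilon)\to F(t,0,0)$ as $\epsilon\downarrow0$.
\end{lem}

\begin{proof}
It is enough to show that $Y[V(t-\epsilon)]$, computed with the curves $X_i=X_i^{\epsilon,0,0}$, converges to $g(t,0,0)$ in probability. Let $\Gamma=\{z\ge(A+1)|y|-1\}$. By \eqref{eq:Xlower}, the probability that all the curves stay in $\Gamma$ tends to $1$. So we may replace $V(t-\epsilon)$ by $V_\epsilon=V(t-\epsilon)\mathbf 1_\Gamma$. Outside a bounded set, $\Gamma$ lies in the region \eqref{eq:decay}. Hence $V_\epsilon\le C(2+z)^{-4}\mathbf 1_{z\ge-1}$ for small $\epsilon$.

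Substituting $y=\sqrt\epsilon\,v$, we have
\[
	Y[V_\epsilon]=\int_\R N_\epsilon(v)\dd v,\qquad N_\epsilon(v)=\sqrt\epsilon\sum_iV_\epsilon\big(\sqrt\epsilon\,v,X_i(\sqrt\epsilon\,v)\big).
\]
The function $\int_\xi^\infty\ai^2$ is asymptotic to $|\xi|^{1/2}/\pi$ as $\xi\to-\infty$, and is bounded by $C(1+\xi_-)^{1/2}e^{-\xi_+}$. Thus
\[
	\sqrt\epsilon\,\rho^\epsilon(\sqrt\epsilon\,v,z)\to\frac1\pi(z-v^2)_+^{1/2},\qquad
	\sqrt\epsilon\,\rho^\epsilon(\sqrt\epsilon\,v,z)\le C\big(1+(z-v^2)_+\big)^{1/2}e^{-(v^2-z)_+}.
\]
For $z\ge-1$, the integral of the last bound over $v$ is at most $C(2+z)$. Therefore $\E N_\epsilon(v)$ is dominated by an integrable function of $v$, and it converges to
\[
	n(v)=\frac1\pi\int(z-v^2)_+^{1/2}V(t,0,z)\dd z .
\]
For fixed $y$ the points $X_i(y)$ form a determinantal process with a symmetric kernel. The variance of a linear statistic is then at most the expected sum of the squares of its terms, and so $\operatorname{Var}N_\epsilon(v)=O(\sqrt\epsilon)$. By dominated convergence, $\int\E|N_\epsilon(v)-n(v)|\dd v\to0$. Finally,
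\[
	\int_\R n(v)\dd v=\frac12\int_0^\infty zV(t,0,z)\dd z=\int_0^\infty z\,g_{zz}(t,0,z)\dd z=g(t,0,0). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:mean} and~\ref{thm:comp}]
The bound \eqref{eq:poly} holds by Lemma~\ref{lem:apriori} in the setting of Theorem~\ref{thm:mean}, and by assumption in that of Theorem~\ref{thm:comp}. Apply Lemma~\ref{lem:cutoff} with $s_1=s$, and let $s_2\uparrow t$ using Lemma~\ref{lem:short}. This gives \eqref{eq:comp}. For a solution, $\cR=0$, and we obtain \eqref{eq:mean}.
\end{proof}

\section{The KPZ fixed point is a log-concave solution: proof of Theorem~\ref{thm:exist}}\label{sec:exist}

Let $h\in\UC$, with $h(y)\le A(1+|y|)$ and $A\ge1$. For integers $k>A$, define
\begin{equation}\label{eq:bk}
	b_k(y)=\max\Big(\sup_{y'}\big(h(y')-k|y-y'|\big),\ (A+1)|y|-k\Big)+\frac2k .
\end{equation}
These functions are continuous, satisfy $h+2/k\le b_k\le(A+2)(1+|y|)$, and decrease pointwise to $h$. By \eqref{eq:Xlower}, outside a random compact set we have $X_1>b_k$ for all $k$. If $X_1>h$ everywhere, the increasing open sets $\{y:X_1(y)>b_k(y)\}$ cover this compact set. Therefore, almost surely,
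\begin{equation}\label{eq:union}
	\{X_1>h\text{ on }\R\}=\bigcup_k\{X_1\ge b_k\text{ on }\R\}.
\end{equation}

\subsection{Smoothness and the upper tail}

\begin{lem}\label{lem:smooth}
The function $F_h$ is smooth, satisfies $0<F_h<1$, is regular at $+\infty$, solves \eqref{eq:KP}, and satisfies \textup{(U)}. Moreover,
\begin{equation}\label{eq:strict}
	F_h(t,x,r)=\prob(X_1>h\text{ on }\R).
\end{equation}
\end{lem}

\begin{proof}
Consider all nonnegative $V\in C_c^\infty$ supported in $\Omega_{A+2}$. We have $\cT[V](t,x,r)=\cT[V(x+\cdot,r+\cdot)](t,0,0)$. For bounded $(x,r)$, the translated potential is supported in a fixed set $\Omega_{A'}$. For $r\ge(A+2)|x|$, it is supported in $\Omega_{A+2}$. Lemmas~\ref{lem:det} and~\ref{lem:bounds} and Hadamard's inequality therefore give the following, uniformly in $V$.
\begin{itemize}
\item Each derivative of $\cT[V]$ is locally bounded, and is bounded on $\{r\ge(A+2)|x|\}$ locally uniformly in $t>0$.
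\item $\cT[V]$ has a locally bounded analytic extension in $r$ to the strip $|\operatorname{Im}r|<1$.
\end{itemize}
By the theorems of Arzel\`a-Ascoli and Montel, these properties pass to pointwise limits.

Let $V$ increase to $+\infty$ on the open set $\{z<b_k(y)\}$ while vanishing outside it. By \eqref{eq:var}, $\cT[V]\to F_{b_k}$. By \eqref{eq:union}, $F_{b_k}$ converges to the right-hand side of \eqref{eq:strict}, which we call $\widetilde F$. So $\widetilde F$ has the two properties above. For $\epsilon>0$ we have $\widetilde F(t,x,r)\le F_h(t,x,r)\le\widetilde F(t,x,r+\epsilon)$, and continuity gives \eqref{eq:strict}. In particular, $F_h$ is smooth, is analytic in $r$, and satisfies (ii) of Definition~\ref{def:sol}.

By \eqref{eq:Xlower}, $X_1-h\ge r-A(1+|x|)-A^2t/2-t^{1/3}\Xi$ on $\R$. Hence $1-F_h\le Ce^{-cr}$ for $r\ge2A(1+|x|)$ and $t\le T$, which is (i). Since $h\not\equiv-\infty$, we also have $F_h\to0$ as $r\to-\infty$. A nonconstant monotone analytic function is strictly monotone, so $0<F_h<1$.

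By \cite{QR}, $\phi$ satisfies \eqref{eq:KPphi}. Thus the second $r$-derivative of the left-hand side of \eqref{eq:KP} vanishes. The left-hand side tends to $0$ as $r\to+\infty$ by \eqref{eq:decay}, and so \eqref{eq:KP} holds.

Finally, let $(x,r)$ range over a compact subset of $\{r>h(x)\}$. By upper semicontinuity and the linear bound on $h$, there is $\epsilon>0$ such that $r+(y-x)^2/(2t)-h(y)\ge\epsilon$ for all $y$ and all small $t$. Then $F_h\ge\prob(t^{1/3}\Xi\le\epsilon)$, which proves (U).
\end{proof}

\subsection{Gaussian concavity and the lower tail}

\begin{lem}\label{lem:ehrhard}
The function $F_h$ is Gaussian concave.
\end{lem}

\begin{proof}
Ehrhard's inequality \cite{Ehr} states that, for a Gaussian measure $\nu$, convex sets $C_0,C_1$, and $0<a<1$,
\[
	\Phi^{-1}\big(\nu((1-a)C_0+aC_1)\big)\ge(1-a)\Phi^{-1}(\nu(C_0))+a\Phi^{-1}(\nu(C_1)).
\]
Hence, if $Z$ is a convex function of a Gaussian vector, then $\Phi^{-1}(\prob(Z\le r))$ is concave in $r$.

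Choose points $y_n$ such that the pairs $(y_n,h(y_n))$ are dense in the finite part of the graph of $h$. Set
\[
	Z_n=\max_{l\le n}\big(h(y_l)-X_1^{t,x,0}(y_l)\big).
\]
The largest eigenvalue is a convex function of a Hermitian matrix. By (A4), $Z_n$ is therefore a limit in law of convex functions of Gaussian vectors. It has no atoms, so $\Phi^{-1}(\prob(Z_n\le r))$ is concave. By \eqref{eq:var} and the continuity of $X_1$, $\prob(Z_n\le r)\downarrow F_h(t,x,r)$.
\end{proof}

\begin{lem}\label{lem:LtoL}
If a smooth Gaussian concave function $F$ satisfies \textup{(U)} and \textup{(L$'$)}, then it satisfies \textup{(L)}.
\end{lem}

\begin{proof}
Let $\gamma(x_0)<h(x_0)$. Choose $r_0<h(x_0)$ and a bounded open interval $I\ni x_0$ such that $\gamma<r_0$ on $I$. Choose $r_1>\sup_{\bar I}h$. Write $G=\Phi^{-1}(F)$. By (U), $G(t,x,r_1)\ge0$ for $x\in I$ and small $t$.

Suppose that $x\in I$ and $\log F(t,x,r_0)\le-1$. Then $G(t,x,r_0)\le\Phi^{-1}(1/e)<0$, and the Gaussian tail gives $G(t,x,r_0)^2\ge c|\log F(t,x,r_0)|$. By concavity, at $r=\gamma(x)$ we have
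\[
	G<0,\qquad \partial_rG\ge\frac{|G(t,x,r_0)|}{r_1-r_0}.
\]
The function $-(\log\Phi)''$ is positive and tends to $1$ at $-\infty$, so it is bounded below by a positive constant on $(-\infty,0]$. Thus, at $r=\gamma(x)$,
\[
	-\phi=-(\log\Phi)''(G)(\partial_rG)^2-(\log\Phi)'(G)\,\partial_r^2G\ge c'|\log F(t,x,r_0)|.
\]
Since $\phi\le0$ everywhere, we obtain
\[
	-\int_\R\phi(t,x,\gamma(x))\dd x\ge c'\int_I\big(|\log F(t,x,r_0)|-1\big)\dd x,
\]
and the right-hand side tends to $\infty$ by (L$'$).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
By the last three lemmas, it remains to check (L$'$) and (L$''$). Suppose that $h(x_0)=r+2\delta$ with $\delta>0$. For $|x-x_0|\le\sqrt{\delta t}$ and small $t$, the cubic lower tail of $\Fgue$ \cite{TW94} gives
\[
	F_h(t,x,r)\le\prob\big(X_1(x_0)\ge h(x_0)\big)\le\Fgue(-\delta t^{-1/3})\le e^{-c/t}.
\]
This proves (L$''$). For an open interval $I\ni x_0$ it also gives $\int_I\log F_h\dd x\le-c't^{-1/2}$, which proves (L$'$).
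\end{proof}

\section{The limit at time zero: proof of Theorem~\ref{thm:unique}}\label{sec:unique}

Let $F$ be a log-concave solution that satisfies (U), and use the notation \eqref{eq:gVW}. Take $A$ large enough for both $h$ and $F$. Fix $t\in(0,T)$ and $x,r\in\R$, and write $X_i=X_i^{t,x,r}$. By Theorem~\ref{thm:mean},
\begin{equation}\label{eq:start}
	F(t,x,r)=\lim_{s\downarrow0}F(t+s,x,r)=\lim_{s\downarrow0}\E\,e^{-Y_s},\qquad Y_s=\sum_i\int V(s,y,X_i(y))\dd y .
\end{equation}
The curves do not depend on $s$. We study $Y_s$ on the event that $X_1$ stays above $h$, and then on the event that it passes below.

\subsection{The inequality $F\ge F_h$}

Fix $k$, and let $b=b_k$ be as in \eqref{eq:bk}. In the variable $z$, the function $g$ is convex and decreases to $0$. Hence
\[
	\int_{z_0}^\infty V(s,y,z)\dd z=2|g_z(s,y,z_0)|\le2k\,g(s,y,z_0-1/k).
\]
On the event $\{X_1\ge b\}$ all the curves lie above $b$. Since $\rho^{t,x,r}\le C(1+|z|)^{1/2}$, we find
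\begin{align*}
	\E[Y_s;\ X_1\ge b]&\le\iint_{z\ge b(y)}\rho^{t,x,r}\,V(s)\dd y\dd z\\
	&\le C_k\sum_{n\ge0}\int\big(1+|b(y)|+n\big)^{1/2}g\big(s,y,b(y)+n-\tfrac1k\big)\dd y .
\end{align*}
Recall that $b(y)\ge(A+1)|y|-k$. When $|y|+n$ is large, Definition~\ref{def:sol}(i) bounds the integrand by $C(|y|+n)^{-3}$, uniformly in $s$. When $|y|+n$ is bounded, the integrand tends to $0$ uniformly by (U), because $b-1/k$ is continuous and larger than $h$. So the expectation tends to $0$.

By \eqref{eq:start}, $F(t,x,r)\ge\prob(X_1\ge b_k\text{ on }\R)$. Letting $k\to\infty$, and using \eqref{eq:union} and \eqref{eq:strict}, we obtain $F\ge F_h$.

\subsection{Cases (a) and (b)}

By \eqref{eq:var} and \eqref{eq:start}, the reverse inequality follows once we show that
\begin{equation}\label{eq:goal}
	Y_s\to\infty\text{ in probability on the event }\{X_1(y)<h(y)\text{ for some }y\}.
\end{equation}
In case (a), apply (L) to the continuous curve $\gamma=X_1$. Since $Y_s\ge-2\int\phi(s,y,X_1(y))\dd y$, we obtain \eqref{eq:goal}. Case (b) reduces to case (a) by Lemma~\ref{lem:LtoL}. Together with Theorem~\ref{thm:exist}, case (a) proves the first assertion of Theorem~\ref{thm:unique}.

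\subsection{Case (c)}

In this case we know only that $V$ has large mass near the graph of $h$. For $\epsilon>0$, set
\[
	m_s^\epsilon(y)=\int_{h(y)-\epsilon}^{h(y)+\epsilon}V(s,y,z)\dd z=2|g_z(s,y,h(y)-\epsilon)|-2|g_z(s,y,h(y)+\epsilon)| .
\]
By (L$''$) and (U), $g\to\infty$ at height $h(y)-\epsilon/2$, and $g\to0$ at height $h(y)+\epsilon/2$. By convexity, the first term on the right tends to $\infty$ and the second to $0$. Thus
\begin{equation}\label{eq:mass}
	m_s^\epsilon(y)\to\infty\qquad\text{for every }y\text{ and }\epsilon .
\end{equation}
The next lemma says that a Brownian path cannot cross such a wall without being killed.

\begin{lem}\label{lem:wall}
Let $B$ be a Brownian motion on $[-a,\infty)$ with any initial distribution. On the event that $B(y)=h(y)$ for some $y\in[-a,a]$, we have $\int_{-a}^{a+2}V(s,y,B(y))\dd y\to\infty$ in probability as $s\downarrow0$.
\end{lem}

\begin{proof}
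Fix $K>0$ and $\delta\in(0,1)$. We first claim that there is $c_0>0$, depending only on the H\"older constant of $h$ on $[-a,a+2]$, such that
\begin{equation}\label{eq:trial}
	\prob\Big(\int_{y_0}^{y_0+\delta}V(s,y,B(y))\dd y>K\ \Big|\ B(y_0)=h(y_0)\Big)\ge c_0
\end{equation}
for all small $s$, uniformly in $y_0\in[-a,a+1]$.

Let $\epsilon=\sqrt\delta$, and let $G_s$ be the set of $y\in[y_0+\delta/2,y_0+\delta]$ with $m_s^\epsilon(y)\ge L$. By \eqref{eq:mass}, for each $L$ the set $G_s$ has measure at least $\delta/4$ for small $s$, uniformly in $y_0$. Define
\[
	Z=\int_{G_s}\frac{V(s,y,B(y))\,\mathbf 1_{|B(y)-h(y)|\le\epsilon}}{m_s^\epsilon(y)}\dd y .
\]
For each $y$, the integrand is a probability density evaluated at $B(y)$. By the H\"older condition, this density is supported within distance $C\sqrt\delta$ of $h(y_0)$. Hence $\E Z\ge c\sqrt\delta$. Since $p(y,z)\le y^{-1/2}$,
\[
	\E Z^2\le2\iint_{0<y<y'<\delta}\frac{\dd y\dd y'}{\sqrt{y(y'-y)}}\le C\delta .
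\]
The Paley-Zygmund inequality gives $\prob(Z\ge c\sqrt\delta/2)\ge c_0$. The integral in \eqref{eq:trial} is at least $LZ$, so the claim follows by choosing $L>2K/(c\sqrt\delta)$.

Let $\tau_1$ be the first zero of $B-h$, and let $\tau_{n+1}$ be the first zero in $[\tau_n+\delta,\infty)$. By \eqref{eq:trial} and the strong Markov property,
\[
	\limsup_{s\downarrow0}\prob\Big(\tau_1\le a,\ \int_{-a}^{a+2}V(s,y,B(y))\dd y\le K\Big)\le(1-c_0)^n+\prob(\tau_1\le a,\ \tau_n>a+1).
\]
By the law of the iterated logarithm at $\tau_1$ and the H\"older condition, $B-h$ changes sign infinitely often in $(\tau_1,\tau_1+1)$. So the last probability tends to $0$ as $\delta\to0$. Now let $n\to\infty$.
\end{proof}

If $X_1(y)<h(y)$ for some $y$, then by \eqref{eq:Xlower} and continuity, $X_1$ meets the graph of $h$ in $[-a,a]$ for some integer $a$. Convergence in probability is preserved under an absolutely continuous change of measure. Hence (A4) and Lemma~\ref{lem:wall} give \eqref{eq:goal}. This completes the proof of Theorem~\ref{thm:unique}.

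\end{document}
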